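\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\af}{a_{\mathrm f}}
\newcommand{\en}{\mathsf e}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
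\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\step}[2]{\par\smallskip\noindent\textit{Step #1. #2.}\par\nobreak}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[Global theory for free-boundary ideal MHD]{Global well-posedness and scattering for the incompressible free-boundary ideal MHD equations on three-dimensional flux tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global smooth solutions of the three-dimensional incompressible free-boundary ideal magnetohydrodynamic equations with a tangential magnetic field. There is no surface tension, dissipation, or symmetry assumption. The plasma fills an infinite tube of arbitrary bounded cross-section and is close to a uniform axial field. The Taylor coefficient of this equilibrium is zero, and that of a perturbation is produced by the interaction of two Alfv\'en waves. We show that if the coefficient computed from the two \emph{free} waves is quantitatively positive, then the solution is global and unique, keeps the Taylor sign for all time, and scatters. The hypothesis is necessary for the Taylor sign in this regime, up to a cubic error. It holds on an open set of data containing a weakly twisted tube released from rest. The proof combines a high order energy, whose weights match the decay of the Taylor coefficient, with pointwise estimates one derivative below.
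\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of an ideal incompressible plasma with a free surface in $\R^3$. The velocity $u$, the magnetic field $B$, the total pressure $p$, and the plasma region $\Om_t$ satisfy the magnetohydrodynamic (MHD) system
\begin{equation}\label{eq:MHD}
\begin{cases}
D_tu+\nabla p=B\cdot\nabla B,\qquad D_tB=B\cdot\nabla u &\text{in }\Om_t,\\
\diver u=\diver B=0&\text{in }\Om_t,\\
V_{\Ga_t}=u\cdot n,\qquad B\cdot n=0,\qquad p=0&\text{on }\Ga_t=\pa\Om_t.
\end{cases}
\end{equation}
We write $D_t=\pa_t+u\cdot\nabla$, $n$ for the outer unit normal, and $V_{\Ga_t}$ for the normal speed of the surface. The Sobolev theory of \eqref{eq:MHD} depends on the Taylor sign condition
\begin{equation}\label{eq:Taylor}
-\pa_np>0\qquad\text{on }\Ga_t.
\end{equation}
For any smooth bounded connected domain $D\subset\R^2$, the straight flux tube
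\begin{equation}\label{eq:tube}
\Om_t=D\times\R,\qquad u=0,\qquad B=e_3,\qquad p=0
\end{equation}
is an equilibrium. We study its perturbations for all positive times.

\subsection{Previous work}

\subsubsection{The incompressible Euler equations}
When $B=0$, Ebin \cite{Ebin} showed that the problem is ill-posed if \eqref{eq:Taylor} fails. Under \eqref{eq:Taylor}, a priori estimates are due to Christodoulou and Lindblad \cite{CL}, and local solutions to Lindblad \cite{Lindblad} and Coutand and Shkoller \cite{CS}. Small irrotational gravity waves in three dimensions are global by dispersion \cite{GMS,Wu}. Sideris \cite{Sideris} constructed a finite-dimensional family of global affine motions.

\subsubsection{Local theory for free-boundary ideal MHD}
Hao and Luo obtained a priori estimates under the Taylor sign condition \cite{HL14} and examples of ill-posedness without it \cite{HL20}. Gu and Wang \cite{GW} constructed local solutions on a periodic slab. Ifrim, Pineau, Tataru, and Taylor \cite{IPTT} proved Hadamard well-posedness for $s>5/2$ on bounded domains of any topology, in spaces with extra regularity along $B$. Hao and Yang \cite{HY}, whose paper is our starting point, removed this extra regularity for $5/2<s<4$ on domains diffeomorphic to a ball. They also showed that the solution map is nowhere locally uniformly continuous. These well-posedness results are local in time, and the lifespan depends on a positive lower bound for $-\pa_np$.

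\subsubsection{Global solutions}
In the whole space, small localized perturbations of a constant field are global, because the two Alfv\'en waves separate. This was discovered by Bardos, Sulem, and Sulem \cite{BSS}, and proved by weighted energy methods in \cite{HXY,CaiLei18,WZ}. With a free surface, Wang and Xin \cite{WX} obtained global solutions in the presence of resistivity, surface tension, and a transversal field. For the ideal equations in two dimensions, Cai and Lei \cite{CaiLei24} treated current-vortex sheets, and Cai \cite{Cai} treated \eqref{eq:MHD} in a strip.

In two dimensions a nonzero tangential field controls the only direction of the boundary, and \eqref{eq:Taylor} is not needed. In three dimensions the field gives no control across field lines. Cai remarks in \cite{Cai} that the three-dimensional problem is unclear even locally in time, and Luo and Yang \cite[Section~1.1.2]{LY} record global well-posedness for free-boundary ideal MHD as open. The basic obstacle is that the mechanism behind global existence works against \eqref{eq:Taylor}. The pressure is bilinear in the two waves, so the Taylor coefficient tends to zero as they separate.

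\subsection{Main results}

Here is an informal version of our results. The precise statements are Theorems~\ref{thm:main} and~\ref{thm:scattering}.

\begin{theorem}\label{thm:informal}
Consider a smooth perturbation of \eqref{eq:tube} whose Alfv\'en waves $u\pm(B-e_3)$ have size $\eps\langle x_3\rangle^{-\sigma}$, where $\sigma>1$ and $\eps$ is small. Suppose that the two free waves issued from the data satisfy the Taylor sign condition for all $t\ge0$, in the sense of Definition~\ref{def:data}. Then:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item System \eqref{eq:MHD} has a unique global smooth solution. It depends continuously on the data and satisfies \eqref{eq:Taylor} at every time.
\item The two waves scatter, and the plasma relaxes locally to a straight flux tube at rest.
\end{enumerate}
\end{theorem}

\begin{remark}
The sign hypothesis involves only a linear Poisson problem in the straight tube. It holds, for every cross-section $D$, on a neighborhood of the twisted tube at rest
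\[
u_0=0,\qquad B_0=e_3+\eps\langle x_3\rangle^{-\sigma}(-x_2,x_1,0).
\]
It requires both waves to be present along the whole tube, so the data are not compactly supported. We make no global claim for large data, bounded domains, or unbounded cross-sections.
\end{remark}

\subsubsection{Proof strategy}
We use Lagrangian coordinates $y$ in which $B\cdot\nabla=\pa_3$. Put $\pa_\pm=\pa_t\pm\pa_3$ and $w_\pm=\langle y_3\pm t\rangle^{-\sigma}$. The waves $z^\pm$ have size $\eps w_\pm$, and the Taylor coefficient $a$ has size $\eps^2w_+w_-$. At the highest order, the normal displacement $\varphi$ of the surface is modeled by
\[
\pa_+\pa_-\varphi+a\,|\nabla_\Ga|\varphi=0.
\]
The last term is small, but treating it as a perturbation loses derivatives. If we take the primitives of $w_\pm$ as new characteristic coordinates, then $w_+w_-$ becomes a constant and infinite time becomes finite. This tells us to weight the energy of $z^\pm$ by exactly $1/w_\pm$. The energy of $z^+$ then produces the boundary term $(a/w_+)\pa_+\varphi^2$, and $a/w_+\simeq\eps^2w_-$ is almost constant along $\pa_+$.

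These weights are too weak to give $|z^\pm|\lesssim\eps w_\pm$, which is needed to keep the sign of $a$. We propagate the pointwise bounds one derivative lower, by integration along characteristics. That step loses a derivative of the flow map, but the lost derivative is needed without any weight. We recover it from the energy flux through characteristic hypersurfaces.

Since $\inf a=0$ even at $t=0$, the local theorems above do not apply to the infinite tube. We bend it into a solid torus of large radius and apply \cite{IPTT} there. The cutoff needed to close the tube could destroy the Taylor sign. We restore the sign with a weak potential flow, concentrated so that its interaction with the given waves is negligible.

Several tools are borrowed. Weights adapted to the Alfv\'en characteristics go back to \cite{BSS,HXY,CaiLei18}, and are used with free boundaries in \cite{CaiLei24,Cai}. The good unknown and the ghost weight are due to Alinhac \cite{Al89,Al01}, and the former is applied to \eqref{eq:MHD} in \cite{GW}. The view of \eqref{eq:MHD} as two Euler systems with exchanged transport velocities is developed in \cite{IPTT}. The pointwise div--curl inequality comes from \cite{CL}; see also \cite[Section~4]{HY}.

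\subsubsection{Main contributions}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em,itemsep=3pt]
\item \emph{Global well-posedness in three dimensions.} To our knowledge, this is the first global existence theorem for an open set of data for \eqref{eq:MHD} in three dimensions. Vorticity and current are allowed. Only finitely many derivatives must be small, and no analyticity is used.
\item \emph{A criterion for the Taylor sign at all times.} The nonlinear coefficient agrees with that of the free waves up to a relative error $O(\eps)$, uniformly in space and time.
\item \emph{An energy estimate with a vanishing Taylor coefficient.} The estimate loses no derivatives and is uniform in time, although the coefficient tends to zero both as $t\to\infty$ and as $|x_3|\to\infty$.
\end{enumerate}

\subsubsection{Notations}
We write $y=(y',y_3)$, $\Om_*=D\times\R$, $\Ga_*=\pa D\times\R$, and $n_*$ for the outer unit normal of $\Ga_*$. The gradient in $y$ is $\pa$, with $(\pa v)_{ij}=\pa_jv_i$. Repeated indices are summed, and $\langle s\rangle=(1+s^2)^{1/2}$. We use the cells and norms
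\[
Q_s=D\times(s-1,s+1),\qquad \|\phi\|_{k,s}=\|\phi\|_{H^k(Q_s)}.
\]
For a function $f$ on $\R$ we put $f_\pm=f(y_3\pm t)$, so that $\pa_\mp f_\pm=0$. In an estimate on $Q_s$, such weights are evaluated at $y_3=s$. Products are estimated by Moser's inequality
\begin{equation}\label{eq:Moser}
\Big\|\prod_i\pa^{\alpha_i}\phi_i\Big\|_{0,s}\le C_k\sum_i\|\phi_i\|_{k,s}\prod_{j\ne i}\|\phi_j\|_{L^\infty(Q_s)},\qquad\sum_i|\alpha_i|\le k.
\end{equation}
Constants $C,c>0$ depend only on the fixed parameters $D,\sigma,N,A$, and $C_k$ may also depend on $k$. They do not depend on $\eps$ or on time unless we say so.

\subsubsection{Paper structure}
Section~\ref{sec:setup} introduces the coordinates, states the theorems, and proves the elliptic estimates. Section~\ref{sec:low} contains the pointwise bounds and the persistence of the Taylor sign. Section~\ref{sec:energy} proves the energy estimate. Section~\ref{sec:tori} constructs the approximate solutions, and Section~\ref{sec:proof} completes the proofs.

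\section{Flux coordinates, main theorems, and elliptic estimates}\label{sec:setup}

We first rewrite \eqref{eq:MHD} as a constrained one-dimensional wave equation. We then define the class of data, state the theorems, and check that the class contains the examples mentioned above. Throughout, $\sigma>1$, an integer $N\ge5$, and $A\ge1$ are fixed.

\subsection{Flux coordinates}
We describe the plasma by a volume preserving embedding $X(t,\cdot):\overline{\Om_*}\to\R^3$ with
\[
\Om_t=X(t,\Om_*),\qquad u\circ X=\pa_tX,\qquad B\circ X=\pa_3X.
\]
At the initial time, one obtains such a map by parametrizing a cross-section so that the magnetic flux becomes Lebesgue measure on $D$, and then following the field lines. Put $F=\pa X$. From now on $p$ denotes the pressure composed with $X$. We write $\nabla=F^{-T}\pa$ for the Eulerian gradient, and $\diver$ and $\curl$ are formed with $\nabla$. Then \eqref{eq:MHD} is equivalent to
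\begin{equation}\label{eq:L}
\pa_+\pa_-X+\nabla p=0,\qquad\det F=1,\qquad p|_{\Ga_*}=0,\qquad\text{where }\pa_\pm=\pa_t\pm\pa_3.
\end{equation}
Define
\[
z^\pm=\pa_\pm X\mp e_3,\qquad M^\pm=F^{-1}\pa z^\pm,\qquad g=F^{-1}F^{-T},\qquad L=-\pa_kg^{kl}\pa_l.
\]
The matrix $F^{-1}$ is a polynomial in $F$, and $L=-\nabla\cdot\nabla$ by the Piola identity. We have $\pa_\pm F=\pa z^\pm=FM^\pm$, $\diver z^\pm=\tr M^\pm=0$, and
\begin{equation}\label{eq:comm}
\pa_\mp z^\pm=-\nabla p,\qquad\pa_\pm\nabla_i=\nabla_i\pa_\pm-(\nabla_iz^\pm_j)\nabla_j.
\end{equation}
Taking the divergence and the $y$-gradient of the first equation gives
\begin{gather}
Lp=\tr(M^+M^-),\label{eq:p}\\
\pa_\mp M^\pm=-M^\mp M^\pm-\cH p,\qquad\cH p:=F^{-1}\pa(F^{-T}\pa p).\label{eq:M}
\end{gather}
On $\Ga_*$ we set
\[
a=-\pa_{n_*}p,\qquad\nu=F^{-T}n_*,\qquad\text{so that}\quad\nabla p=-a\nu.
\]
The physical Taylor coefficient is $|\nu|a$. Thus \eqref{eq:Taylor} means $a>0$.

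\subsection{Free waves and admissible data}
Let
\begin{equation}\label{eq:wh}
w(s)=\langle s\rangle^{-\sigma},\qquad h(s)=\langle s\rangle^{-\min\{\sigma,2\}},\qquad W=w_+w_-.
\end{equation}
For a bounded function $G$ on $\Om_*$, let $q$ be the bounded solution of $-\Delta q=G$ with $q|_{\Ga_*}=0$, and put $\fa[G]=-\pa_{n_*}q$.

The data are $X(0)=X_0=\id+\zeta$ and $\pa_tX(0)=v_0$, so that $z_0^\pm=v_0\pm\pa_3\zeta$. The free waves are $z_0^\pm(y\pm te_3)$. Their Taylor coefficient is
\[
\af(t,\cdot)=\fa\Big[\tr\big(\pa z_0^+(\cdot+te_3)\,\pa z_0^-(\cdot-te_3)\big)\Big].
\]

\begin{definition}\label{def:data}
A smooth pair $(X_0,v_0)$ is $(\eps,A)$-admissible if the following hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.6em]
\item $\det\pa X_0=1$ and $\tr((\pa X_0)^{-1}\pa v_0)=0$.
\item The functions $\pa^\alpha\zeta$ and $\pa^\alpha z_0^\pm/w(y_3)$ are bounded for every $\alpha$, and bounded by $A\eps$ for $|\alpha|\le N+2$. Moreover, $|\pa^\alpha\pa_3(z_0^\pm/w)|\le A\eps h(y_3)$ for $|\alpha|\le2$.
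\item $\af\ge A^{-1}\eps^2W$ on $[0,\infty)\times\Ga_*$.
\end{enumerate}
\end{definition}

\subsection{Global well-posedness and scattering}

\begin{theorem}\label{thm:main}
There are $\eps_0,C>0$, depending only on $D,\sigma,N,A$, such that the following statements hold for $0<\eps\le\eps_0$ and every $(\eps,A)$-admissible datum.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item Problem \eqref{eq:L} has a smooth solution on $[0,\infty)\times\overline{\Om_*}$, and each $X(t,\cdot)$ is an embedding. For every $T<\infty$, it is the unique solution on $[0,T]$ in the class
\begin{equation}\label{eq:class}
X-X_0\in C^1([0,T];H^k(\Om_*)),\qquad p\in C([0,T];H^k(\Om_*))\qquad\text{for all }k.
\end{equation}
\item For all $t\ge0$ and $s\in\R$,
\begin{gather}
\|X(t)-\id\|_{N,s}\le C\eps,\qquad\|z^\pm(t)-z_0^\pm(\cdot\pm te_3)\|_{N-1,s}\le C\eps^2w_\pm,\label{eq:main-low}\\
\sum_{1\le|\alpha|\le N}\int_{\Om_*}\frac{|\pa^\alpha z^\pm(t)|^2}{w_\pm}\,dy\le C\eps^2.\label{eq:main-high}
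\end{gather}
\item On $[0,\infty)\times\Ga_*$,
\begin{equation}\label{eq:main-Taylor}
|a-\af|\le C\eps^3W,\qquad a\ge(2A)^{-1}\eps^2W>0.
\end{equation}
\item If $(\eps,A)$-admissible data converge to $(X_0,v_0)$ in $C^\infty_{\rm loc}$, with the bounds in \textup{(b)} uniform for each $\alpha$, then the solutions converge in $C^\infty_{\rm loc}([0,\infty)\times\overline{\Om_*})$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:scattering}
For the solution in Theorem~\ref{thm:main}, there are fields $z_\infty^\pm(y)$ and $\zeta_\infty(y')$ such that
\begin{align*}
\|z^\pm(t,\cdot\mp te_3)-z^\pm_\infty\|_{N-1,s}&\le C\eps^2\min\{w(s),\langle t\rangle^{1-\sigma}\},&&s\in\R,\\
\|X(t)-\id-\zeta_\infty\|_{N-1,s}&\le C\eps\langle t\rangle^{1-\sigma},&&|s|\le t/2.
\end{align*}
The image of $\id+\zeta_\infty$ is a straight tube $D_\infty\times\R$ with $|D_\infty|=|D|$, and $(u,B)\to(0,e_3)$ locally uniformly.
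\end{theorem}

System \eqref{eq:MHD} is invariant under $(u,B,p)(t)\mapsto(\beta u,\beta B,\beta^2p)(\beta t)$. The theorems therefore cover waves of any size, provided the axial field is strong enough.

\subsection{Elliptic estimates and examples}

\begin{lemma}\label{lem:elliptic}
Let $g$ be a smooth symmetric matrix on $\overline{\Om_*}$ with $g\ge\Lambda^{-1}I$ and $\|g\|_{C^1}\le\Lambda$, and let $L=-\pa_kg^{kl}\pa_l$. For bounded $G$, the problem $Lq=G$, $q|_{\Ga_*}=0$ has a unique solution with $\sup_s\|q\|_{1,s}<\infty$. It satisfies the following bounds, with constants depending on $D$ and $\Lambda$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item $\|q\|_{C^1(Q_s)}\le C\sup_re^{-c|r-s|}\|G\|_{L^4(Q_r)}$.
\item If $G$ is smooth and $k\ge1$, then
\[
\|q\|_{k+1,s}\le C_k\sum_{r\in\{s-1,s,s+1\}}\big(\|G\|_{k-1,r}+\|g\|_{k,r}\|q\|_{C^1(Q_r)}\big).
\]
\item If $G\ge0$, then $\fa[G](y)\ge c\inf_{Q_{y_3}}G\ge0$ for $y\in\Ga_*$.
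\end{enumerate}
\end{lemma}

\begin{proof}
Test the equation with $e^{-4c|y_3-s|}q$. For small $c$, the Poincar\'e inequality on $D$ absorbs the derivative of the weight. We obtain
\[
\int_{\Om_*}e^{-4c|y_3-s|}\big(|\pa q|^2+|q|^2\big)\le C\int_{\Om_*}e^{-4c|y_3-s|}|G|^2.
\]
This gives uniqueness. It also gives existence, by truncating $G$ and passing to the limit. The local $W^{2,4}$ estimates \cite[Chapter~9]{GT} and the embedding $W^{2,4}\subset C^1$ then prove (i).

For (ii), flatten the boundary, apply the $H^2$ estimate to tangential derivatives of order $k-1$, and recover the normal derivatives from the equation. By \eqref{eq:Moser}, the commutators are bounded by $\|\pa g\|_{L^\infty}\|q\|_{H^k}+\|g\|_{H^k}\|\pa q\|_{L^\infty}$. Induction on $k$, on nested cells, proves the claim.

For (iii), the same weighted test applied to the negative part of $q$ shows that $q\ge0$. Take a ball in $Q_{y_3}$ with a fixed radius $r_0$ and center $y_0$, tangent to $\Ga_*$ at $y$. By comparison, $q\ge\frac16(\inf_{Q_{y_3}}G)(r_0^2-|\cdot-y_0|^2)$ on this ball. The bound on the normal derivative follows.
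\end{proof}

Since $H^1(Q_s)\subset L^4(Q_s)$, parts (i) and (ii) have the following consequence. Let $k\ge2$ and $\sup_s\|g\|_{k,s}\le C$. If $m(r)\le C\langle r-s\rangle^{3\sigma}m(s)$ for all $r,s$, then
\begin{equation}\label{eq:temperate}
\|G\|_{k-1,s}\le m(s)\ \text{ for all }s\quad\Longrightarrow\quad\|q\|_{k+1,s}\le C_km(s)\ \text{ for all }s.
\end{equation}

\begin{proposition}\label{prop:examples}
The following data are $(\eps,A)$-admissible for some $A$ and all small $\eps$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item \emph{A twisted tube at rest:} $X_0(y)=(\mathsf R(\vartheta(y_3))y',y_3)$ and $v_0=0$. Here $\vartheta(s)=\eps\int_0^sw$, and $\mathsf R(\vartheta)$ is the rotation by the angle $\vartheta$.
\item \emph{A straining flow in a straight tube:} $X_0=\id$ and $v_0=\eps w(y_3)(\pa_2\psi,-\pa_1\psi,0)$. Here $\psi\in C^\infty(\overline D)$ and $\det\pa^2\psi<0$ on $\overline D$.
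\end{enumerate}
Moreover, condition \textup{(c)} persists, with $2A$ in place of $A$, when $\pa z_0^\pm$ is changed by at most $c\eps w$.
\end{proposition}

\begin{proof}
Conditions (a) and (b) are immediate. In both cases the third components of $z_0^\pm$ vanish, so only the horizontal blocks contribute to the trace defining $\af$. That trace equals $2\eps^2W\cos(\vartheta_++\vartheta_-)$ in case (i), and $-2\eps^2W\det\pa^2\psi$ in case (ii). Lemma~\ref{lem:elliptic}(iii) gives (c). The last assertion follows from Lemma~\ref{lem:elliptic}(i).
\end{proof}

In particular, one may compose these maps $X_0$ with any sufficiently small, compactly supported, volume preserving deformation, and add any sufficiently small, compactly supported, divergence-free velocity. No symmetry remains.

\begin{remark}
The first inequality in \eqref{eq:main-Taylor} is derived from \eqref{eq:main-low} without using (c); see Steps~1 and~2 of Lemma~\ref{lem:low}. A solution obeying \eqref{eq:main-low} can therefore satisfy the Taylor sign only if $\af\ge-C\eps^3W$.

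Positivity at $t=0$ is not enough for this. Take $X_0=\id$ and $v_0=\eps w(y_3)(S(y_3)y',0)$. Here $S$ is a smooth family of symmetric trace-free $2\times2$ matrices of norm one, equal to $\pm S_0$ for $\pm y_3\ge1$. The trace defining $\af$ equals $\eps^2W$ at $t=0$, but equals $-\eps^2W$ for $|y_3|\le t-1$. By Lemma~\ref{lem:elliptic}, $\af\le-c\eps^2W$ at $y_3=0$ for all large $t$.
\end{remark}

\section{Pointwise estimates and persistence of the Taylor sign}\label{sec:low}

This section controls the solution one derivative below the top order. We assume an unweighted bound on the top order derivatives of $X$, which is recovered in Section~\ref{sec:energy}.

\subsection{Weights and bootstrap assumptions}
The closed tubes of Section~\ref{sec:tori} require modified weights. In this section and the next, we fix $T<\infty$ and let $w,h$ be any positive functions, with $w$ smooth and $h$ continuous, such that for all $r,s$
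\begin{equation}\label{eq:weights}
\begin{gathered}
w\le h\le A,\qquad\frac{w(r)}{w(s)}+\frac{h(r)}{h(s)}\le A\langle r-s\rangle^\sigma,\qquad\int_s^{s+2T+2}h\le A,\\
|(\log w)'|\le A,\qquad|(\log w)^{(j)}|\le Ah\quad(j=2,3,4).
\end{gathered}
\end{equation}
We still write $W=w_+w_-$. A smooth solution of \eqref{eq:L} on $[0,T']\times\overline{\Om_*}$, with $T'\le T$, is called \emph{regular} if $F$, $p$, and all their derivatives are bounded. The map $X$ need not be injective or close to the identity. We assume that the initial values satisfy
\begin{gather}
\|F_0\|_{C^{N-1}}\le A,\qquad\|F_0^TF_0-I\|_{C^2}\le A\eps,\label{eq:I1}\\
|\pa^\alpha M_0^\pm|\le A\eps w\quad(|\alpha|\le N-1),\qquad|\pa^\alpha\pa_3(M_0^\pm/w)|\le A\eps h\quad(|\alpha|\le1),\label{eq:I2}\\
\fa[\widetilde G]\ge A^{-1}\eps^2W\ \text{ on }[0,T]\times\Ga_*,\qquad\widetilde G:=\tr\big(M_0^+(\cdot+te_3)M_0^-(\cdot-te_3)\big).\label{eq:I3}
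\end{gather}

Admissible data satisfy \eqref{eq:weights}--\eqref{eq:I3} for every $T$, with the weights \eqref{eq:wh} and a larger $A$. Indeed, $M_0^\pm=\pa z_0^\pm+O(\eps^2w)$, so Lemma~\ref{lem:elliptic}(i) gives
\begin{equation}\label{eq:af-compare}
|\fa[\widetilde G]-\af|\le C\eps^3W.
\end{equation}
The second part of \eqref{eq:I2} follows from (b), from $\pa_3F_0=\frac12\pa(z_0^+-z_0^-)$, and from the identity $\pa z_0^\pm/w=\pa(z_0^\pm/w)+(\log w)'(z_0^\pm/w)\otimes e_3$.

Define
\[
\cD_\pm\phi=w_\pm\,\pa_\pm(\phi/w_\pm),\qquad K^\pm=\cD_\pm M^\pm.
\]
The bootstrap assumptions, for $0\le t\le T'$ and $s\in\R$, are
\begin{equation}\label{eq:B}
\|F\|_{N-1,s}\le A_1,\qquad\|M^\pm\|_{N-2,s}\le A_1\eps w_\pm,\qquad\|K^\pm\|_{1,s}\le A_1\eps w_\pm h_\pm.
\end{equation}
At $t=0$, the first two bounds hold with constants depending only on $A$. Step~1 below then gives $\|\pa_\mp M^\pm(0)\|_{1,s}\le C\eps^2w^2$. Also
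\[
K^\pm(0)=\pm2w\,\pa_3(M_0^\pm/w)+\pa_\mp M^\pm(0).
\]
We can therefore fix $A_1$, depending only on $D,\sigma,N,A$, so that \eqref{eq:B} holds at $t=0$ with $A_1/2$ in place of $A_1$.

\subsection{Comparison with the free waves}

\begin{lemma}\label{lem:low}
Let a regular solution satisfy \eqref{eq:weights}--\eqref{eq:I3} and \eqref{eq:B}. If $\eps$ is small, then on $[0,T']$
\begin{gather}
\|p\|_{N,s}\le C\eps^2W,\qquad|F(t)-F_0|\le C\eps,\label{eq:low-p}\\
\|M^\pm(t)-M_0^\pm(\cdot\pm te_3)\|_{N-2,s}\le C\eps^2w_\pm,\label{eq:low-M}\\
\|K^\pm(t)-K^\pm(0,\cdot\pm te_3)\|_{1,s}\le C\eps^2w_\pm h_\pm,\label{eq:low-K}\\
|a-\fa[\widetilde G]|\le C\eps^3W,\qquad a\ge(2A)^{-1}\eps^2W,\label{eq:low-a}\\
|\pa_\pm\log(a/W)|\le C_*h_\pm.\label{eq:low-da}
\end{gather}
The constant $C_*\ge1$ depends only on $D,\sigma,N,A$.
\end{lemma}

\begin{proof}
We treat the upper signs; the lower ones are symmetric. Integration along $\pa_-$, together with \eqref{eq:weights}, shows that for any function $f$ on $\R$
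\begin{equation}\label{eq:transport}
\|\pa_-\phi\|_{k,s}\le f_+w_-\quad\Longrightarrow\quad\|\phi(t)-\phi(0,\cdot+te_3)\|_{k,s}\le Af_+.
\end{equation}

\step1{The pressure and the waves}
Since $N\ge5$, the space $H^{N-2}(Q_s)$ is an algebra. The first two bounds in \eqref{eq:B} give
\[
\|g\|_{N-1,s}\le C,\qquad\|\tr(M^+M^-)\|_{N-2,s}\le C\eps^2W.
\]
Applying \eqref{eq:temperate} to \eqref{eq:p}, we obtain the bound on $p$. Then \eqref{eq:M} yields
\begin{equation}\label{eq:dM}
\|\pa_\mp M^\pm\|_{N-2,s}\le C\eps^2W,
\end{equation}
and \eqref{eq:low-M} follows from \eqref{eq:transport}. Sobolev embedding gives
\begin{equation}\label{eq:sup}
\|F\|_{C^2(Q_s)}\le C,\qquad\|\pa z^\pm\|_{C^1(Q_s)}\le C\eps w_\pm,\qquad\|p\|_{C^2(Q_s)}\le C\eps^2W.
\end{equation}
In particular $|\pa_tF|\le C\eps(w_++w_-)$, so $|F(t)-F_0|\le C\eps$.

\step2{The Taylor coefficient}
Apply \eqref{eq:transport} to $\pa_-F=FM^-$. This gives $\|F(t)-F_0(\cdot+te_3)\|_{N-2,s}\le C\eps$. By \eqref{eq:I1}, it follows that $\|g-I\|_{2,s}\le C\eps$.

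Let $-\Delta\widetilde p=\widetilde G$ with $\widetilde p|_{\Ga_*}=0$. Then $\|\widetilde p\|_{3,s}\le C\eps^2W$, and
\[
L(p-\widetilde p)=\tr(M^+M^-)-\widetilde G+\pa_k\big((g-I)^{kl}\pa_l\widetilde p\big).
\]
By \eqref{eq:low-M}, the right side is at most $C\eps^3W$ in $H^1(Q_s)$. Hence $\|p-\widetilde p\|_{3,s}\le C\eps^3W$. Since $H^3\subset C^1$, this proves the first part of \eqref{eq:low-a}. The second part follows from \eqref{eq:I3}.

\step3{The normalized derivative}
Write $\cD_+=\pa_+-\ell$, where $\ell=2(\log w)'(y_3+t)$. This operator commutes with $\pa_-$. The spatial derivatives of $\ell$ of orders $1,2,3$ are bounded by $Ch_+$. Also $\|\pa_+F\|_{3,s}\le C\eps w_+\le Ch_+$.

The coefficients of $[L,\cD_+]$ and $[\cH,\cD_+]$ contain either a derivative of $\ell$ or a factor $\pa_+F$ or $\pa\pa_+F$. They never contain $\ell$ undifferentiated. By \eqref{eq:low-p},
\[
\|[L,\cD_+]p\|_{1,s}+\|[\cH,\cD_+]p\|_{1,s}\le C\eps^2Wh_+.
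\]
Next, $\cD_+(M^+M^-)=K^+M^-+M^+\pa_+M^-$. By \eqref{eq:B} and \eqref{eq:dM}, this is at most $C\eps^2Wh_+$ in $H^1(Q_s)$. The same holds for the product in the opposite order.

The function $q=\cD_+p$ vanishes on $\Ga_*$ and solves $Lq=\cD_+\tr(M^+M^-)+[L,\cD_+]p$. Thus \eqref{eq:temperate} gives
\[
\|q\|_{3,s}\le C\eps^2Wh_+.
\]
Since $\pa_+w_-=0$, we have $-\pa_{n_*}q=W\pa_+(a/W)$. With \eqref{eq:low-a}, this proves \eqref{eq:low-da}.

Finally, apply $\cD_+$ to \eqref{eq:M}:
\[
\pa_-K^+=-\cD_+(M^-M^+)-\cH q+[\cH,\cD_+]p.
\]
The right side is at most $C\eps^2w_+h_+w_-$ in $H^1(Q_s)$. Now \eqref{eq:transport} proves \eqref{eq:low-K}.
\end{proof}

\section{High order estimates with characteristic weights}\label{sec:energy}

We keep the hypotheses of Lemma~\ref{lem:low} and estimate $k\ge N$ derivatives of $X$ and $z^\pm$. The case $k=N$ closes the bootstrap. Larger values of $k$ give persistence of smoothness.

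\subsection{Good unknowns}
Choose $\rho\in C^\infty(\overline D)$ with $\rho<0$ in $D$, and with $\rho=0$ and $\pa\rho=n_*$ on $\pa D$. The vector fields
\[
Z_1=\pa_3,\qquad Z_2=(\pa_2\rho)\pa_1-(\pa_1\rho)\pa_2,\qquad Z_3=\rho\,\pa_1
\]
are tangent to $\Ga_*$ and commute with $\pa_\pm$. At every point they span at least a plane. For a word $I\in\{1,2,3\}^k$, let $Z^I$ be the corresponding product and set
\[
\xi=Z^IX,\qquad\cG\phi=Z^I\phi-\xi\cdot\nabla\phi,\qquad V_I^\pm=\cG z^\pm,\qquad P_I=\cG p,\qquad\varphi_I=\xi\cdot\nu.
\]
We measure the top order size on a cell by
\[
\Theta(s)=\frac{\|\pa z^+\|_{k-1,s}}{w_+}+\frac{\|\pa z^-\|_{k-1,s}}{w_-}+\eps\|F\|_{k-1,s},
\]
and put $\Theta^*(s)=\Theta(s-1)+\Theta(s)+\Theta(s+1)$.

\begin{lemma}\label{lem:good}
The good unknowns satisfy
\begin{gather}
\pa_\mp V_I^\pm+\nabla P_I=\mathcal R_I^\pm\qquad\text{in }\Om_*,\label{eq:V}\\
P_I=a\varphi_I,\qquad V_I^\pm\cdot\nu=\pa_\pm\varphi_I\qquad\text{on }\Ga_*,\label{eq:V-bc}
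\end{gather}
where
\begin{equation}\label{eq:V-est}
\|V_I^\pm\|_{0,s}+\|\diver V_I^\pm\|_{0,s}\le C_kw_\pm\Theta,\qquad\|P_I\|_{0,s}+\|\mathcal R_I^\pm\|_{0,s}\le C_k\eps W\Theta^*.
\end{equation}
\end{lemma}

\begin{proof}
\step1{The commutator with the gradient}
Let $\cC\phi=\cG\nabla\phi-\nabla\cG\phi$. Applying $Z^I$ to $\pa\phi=F^T\nabla\phi$, and using $Z^IF=\pa\xi+[Z^I,\pa]X$, we find
\[
F^T\cC\phi=[Z^I,\pa]\phi-\big([Z^I,\pa]X\big)^T\nabla\phi-\sum(Z^{I'}F)^TZ^{I''}\nabla\phi.
\]
The sum runs over the splittings of $I$ into two nonempty subwords. The commutator $[Z^I,\pa]$ has order at most $k$ and no term of order zero. Each term of the sum is a product of derivatives of $\pa F$ and $\pa\nabla\phi$ of total order at most $k-2$. By \eqref{eq:Moser} and \eqref{eq:sup},
\begin{equation}\label{eq:C}
\|\cG\phi\|_{0,s}+\|\cC\phi\|_{0,s}\le C_k\big(\|\pa\phi\|_{k-1,s}+\|F\|_{k-1,s}\|\pa\phi\|_{C^1(Q_s)}\big).
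\end{equation}

\step2{The equations}
Since $\pa_\mp\xi=Z^Iz^\mp$, formula \eqref{eq:comm} gives $\pa_\mp\cG\phi=\cG\pa_\mp\phi-V_I^\mp\cdot\nabla\phi$. Taking $\phi=z^\pm$ proves \eqref{eq:V}, with
\[
\mathcal R_I^\pm=-\cC p-V_I^\mp\cdot\nabla z^\pm.
\]
From $\diver z^\pm=0$ we get $\diver V_I^\pm=-(\cC z_i^\pm)_i$.

On $\Ga_*$ we have $Z^Ip=0$, so $P_I=-\xi\cdot\nabla p=a\varphi_I$. Also $\nu=\nabla\rho$ there, so $\pa_\pm\nu_i=-(\nabla_iz_j^\pm)\nu_j$. Hence
\[
\pa_\pm\varphi_I=(Z^Iz^\pm-\xi\cdot\nabla z^\pm)\cdot\nu=V_I^\pm\cdot\nu.
\]

\step3{The bounds}
By \eqref{eq:Moser} and \eqref{eq:sup},
\[
\|\tr(M^+M^-)\|_{k-2,s}\le C_k\eps W\Theta,\qquad\|g\|_{k-1,s}\|p\|_{C^1(Q_s)}\le C_k\eps W\Theta.
\]
Lemma~\ref{lem:elliptic}(ii) gives $\|p\|_{k,s}\le C_k\eps W\Theta^*$. Now \eqref{eq:V-est} follows from \eqref{eq:C} and \eqref{eq:sup}.
\end{proof}

\subsection{The energy}
Define the densities
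\[
\en^\pm=\sum_I|V_I^\pm|^2+\sum_{|\alpha|=k-1}|\pa^\alpha\curl z^\pm|^2+\eps^2w_\pm^2\sum_{|\alpha|\le k-1}|\pa^\alpha F|^2.
\]

\begin{lemma}\label{lem:coercive}
For every $s$,
\[
\|\pa z^\pm\|_{k-1,s}^2+\eps^2w_\pm^2\|F\|_{k-1,s}^2\le C_k\int_{Q_s}\en^\pm\,dy.
\]
\end{lemma}

\begin{proof}
Fix a point $y$ and freeze $F$ and the fields $Z_j$ there. Let $S$ be a symmetric $k$-linear map from $\R^3$ to $\R^3$, regarded as a possible value of $\pa^kz$. Suppose that the leading parts of all $Z^Iz$, $\pa^{k-1}\curl z$, and $\pa^{k-1}\diver z$ vanish on $S$.

The polynomial field $x\mapsto S(F^{-1}x,\dots,F^{-1}x)$ is then free of curl and divergence. It is therefore the gradient of a homogeneous harmonic polynomial. It also vanishes on a plane through the origin, because the vectors $FZ_j$ span at least a plane. The harmonic polynomial has zero Cauchy data on that plane, so $S=0$.

The pair $(y',F)$ ranges over a compact set. Hence $|S|$ is bounded by a uniform multiple of these leading parts. We estimate the lower order parts by \eqref{eq:Moser} and \eqref{eq:sup}, and use $\diver z^\pm=0$. This gives
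\[
\|\pa^kz^\pm\|_{0,s}\le C_k\Big(\sum_I\|Z^Iz^\pm\|_{0,s}+\|\pa^{k-1}\curl z^\pm\|_{0,s}+\|\pa z^\pm\|_{k-2,s}+\eps w_\pm\|F\|_{k-1,s}\Big).
\]
We have $\|Z^Iz^\pm-V_I^\pm\|_{0,s}\le C_k\eps w_\pm\|F\|_{k-1,s}$. Interpolation bounds $\|\pa z^\pm\|_{k-2,s}$ by a small multiple of $\|\pa^kz^\pm\|_{0,s}$ plus $C_k\|\pa z^\pm\|_{0,s}$. Finally, $\|\pa z^\pm\|_{0,s}\le C\eps w_\pm\|F\|_{0,s}$, by \eqref{eq:sup} and $\det F=1$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:energy}
Under the hypotheses of Lemma~\ref{lem:low}, and for small $\eps$, the following hold for $0\le t\le T'$ and $s_0\in\R$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item $\displaystyle\sum_{1\le|\alpha|\le N}\int_{\Om_*}e^{-|y_3-s_0|/(1+T)}\,\frac{|\pa^\alpha z^\pm|^2}{w_\pm}\,dy\le C\eps^2$.
\item $\|F(t)-F_0(\cdot+te_3)\|_{N-1,s_0}\le C\eps$.
\item Let $k\ge N$, and suppose $|\pa^\alpha F_0|+|\pa^\alpha M_0^\pm|/w\le A_k$ for $|\alpha|\le k-1$. Then
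\[
\|F\|_{k-1,s_0}+\|\pa z^\pm\|_{k-1,s_0}\le C(k,A_k,T).
\]
\end{enumerate}
The smallness of $\eps$ does not depend on $T$ or $k$.
\end{proposition}

\begin{proof}
\step1{The multiplier}
Fix a parameter $r\in\R$. Let $C_*$ be the constant in \eqref{eq:low-da}, and put
\[
\kappa=C_*h+\mathbf 1_{[r-1,r+1]},\qquad\mu(t,y_3)=\exp\Big(-\frac{|y_3-s_0|}{1+T}-\int_{y_3-t}^{y_3+t}\kappa\Big).
\]
By \eqref{eq:weights}, $\mu$ is comparable to $e^{-|y_3-s_0|/(1+T)}$. It also satisfies
\begin{equation}\label{eq:mu}
|\pa_3\mu|\le C\mu,\qquad\pa_\pm\mu\le\Big(\frac1{1+T}-2\kappa_\pm\Big)\mu.
\end{equation}
With $\theta^\pm=\mu/w_\pm$, define
\begin{align*}
\cE&=\int_{\Om_*}\big(\theta^+\en^++\theta^-\en^-\big)\,dy+\sum_I\int_{\Ga_*}(\theta^++\theta^-)\,a\,\varphi_I^2\,dS,\\
\cF&=\int_{\Om_*}\big(\kappa_-\theta^+\en^++\kappa_+\theta^-\en^-\big)\,dy.
\end{align*}
The integrals converge because the solution is regular and $\mu$ decays exponentially. Since $a>0$, we have $0\le\cF\le C\cE$. Since $\kappa\ge w$, Lemma~\ref{lem:coercive} gives
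\begin{equation}\label{eq:absorb}
\int_\R\mu W(\Theta^*)^2\,ds\le C_k\int_{\Om_*}\mu W\Big(\frac{\en^+}{w_+^2}+\frac{\en^-}{w_-^2}\Big)\,dy\le C_k\cF.
\end{equation}

\step2{Bulk terms}
By \eqref{eq:comm},
\[
\pa_-(\curl z^+)_i=-\epsilon_{ijl}\,\nabla_jz_m^-\,\nabla_mz_l^+.
\]
By \eqref{eq:Moser}, this is at most $C_k\eps W\Theta$ in $H^{k-1}(Q_s)$. Also $\pa_-w_+=0$ and $\|\pa_-F\|_{k-1,s}=\|\pa z^-\|_{k-1,s}\le w_-\Theta$. Together with Lemma~\ref{lem:good}, these bounds give
\[
\pa_-\en^+=-2\sum_IV_I^+\cdot\nabla P_I+\mathsf r,\qquad\|\mathsf r\|_{L^1(Q_s)}\le C_k\eps w_+W(\Theta^*)^2.
\]
Multiply by $\theta^+$ and integrate. By \eqref{eq:mu} and \eqref{eq:absorb},
\begin{equation}\label{eq:bulk}
\frac d{dt}\int_{\Om_*}\theta^+\en^+\le\int_{\Om_*}\Big(\frac1{1+T}-2\kappa_-\Big)\theta^+\en^+-2\sum_I\int_{\Om_*}\theta^+V_I^+\cdot\nabla P_I+C_k\eps\cF.
\end{equation}

\step3{The boundary term}
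The Piola identity gives $\int_{\Om_*}\diver Y\,dy=\int_{\Ga_*}Y\cdot\nu\,dS$ for decaying fields $Y$. By \eqref{eq:V-bc},
\[
-2\int_{\Om_*}\theta^+V_I^+\cdot\nabla P_I=-\int_{\Ga_*}\theta^+a\,\pa_+(\varphi_I^2)+2\int_{\Om_*}P_I\big(\theta^+\diver V_I^++V_I^+\cdot\nabla\theta^+\big).
\]
Since $|\nabla\theta^+|\le C\theta^+$, the last integral is at most $C_k\eps\cF$, by \eqref{eq:V-est} and \eqref{eq:absorb}. The boundary integral equals
\[
-\frac d{dt}\int_{\Ga_*}\theta^+a\,\varphi_I^2+\int_{\Ga_*}\pa_+(\theta^+a)\,\varphi_I^2.
\]
Here the exact power of the weight matters. We have $\theta^+a=w_-\,\mu\,(a/W)$ and $\pa_+w_-=0$. Thus \eqref{eq:low-da} and \eqref{eq:mu} give
\[
\pa_+(\theta^+a)\le\Big(\frac1{1+T}-2\kappa_++C_*h_+\Big)\theta^+a\le\frac{\theta^+a}{1+T}.
\]
Insert these estimates in \eqref{eq:bulk}, and add the symmetric inequality for $\en^-$. We obtain
\begin{equation}\label{eq:energy}
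\frac{d\cE}{dt}+2\cF\le\frac{\cE}{1+T}+C_k\eps\cF.
\end{equation}

\step4{Energy bounds}
Let $k=N$, and take $\eps$ so small that $C_N\eps\le1$. At $t=0$ we have $\en^\pm\le C\eps^2w^2$, $a\le C\eps^2w^2$, and $|\varphi_I|\le C$. By \eqref{eq:weights},
\[
\cE(0)\le C\eps^2\int_\R e^{-|s-s_0|/(1+T)}w(s)\,ds\le C\eps^2.
\]
Since $t\le T$, inequality \eqref{eq:energy} gives
\begin{equation}\label{eq:energy-int}
\cE(t)+\int_0^t\cF\,dt'\le C\eps^2,
\end{equation}
uniformly in $s_0$ and $r$. With Lemma~\ref{lem:coercive}, this proves (i).

For general $k$, use $\cF\le C\cE$ in \eqref{eq:energy} to obtain $\cE(t)\le e^{1+C_kt}\cE(0)$. Lemma~\ref{lem:coercive} then bounds $\|\pa z^\pm\|_{k-1,s_0}$. Integrating $\pa_tF=\frac12\pa(z^++z^-)$ in time completes the proof of (iii).

\step5{The flux and the flow map}
Given $t$ and $s_0$, choose $r=s_0+t$. On the set where $0\le t'\le t$ and $|y_3+t'-r|<1$, we have $\kappa_+\ge1$ and $\mu\ge c$. Therefore \eqref{eq:energy-int} and Lemma~\ref{lem:coercive} imply
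\[
\int_0^t\frac{\|\pa z^-(t')\|^2_{N-1,\,r-t'}}{w(r-2t')}\,dt'\le C\eps^2.
\]
Integrate $\pa_-F=\pa z^-$ along $\pa_-$ and apply the Cauchy--Schwarz inequality:
\[
\|F(t)-F_0(\cdot+te_3)\|_{N-1,s_0}\le\int_0^t\|\pa z^-(t')\|_{N-1,\,r-t'}\,dt'\le C\eps\Big(\int_0^tw(r-2t')\,dt'\Big)^{1/2}\le C\eps.
\]
This proves (ii).
\end{proof}

Recall that \eqref{eq:B} holds at $t=0$ with $A_1/2$. By \eqref{eq:low-M}, \eqref{eq:low-K}, and Proposition~\ref{prop:energy}(ii), we conclude that for small $\eps$
\begin{equation}\label{eq:improve}
\text{the bounds \eqref{eq:B} on $[0,T']$ imply the same bounds with $\tfrac34A_1$ in place of $A_1$.}
\end{equation}

\section{Approximation by closed tubes}\label{sec:tori}

We now produce solutions to which the estimates apply. In this section $w$ and $h$ are again the weights \eqref{eq:wh}. The only result on \eqref{eq:MHD} that we import is the following.

\begin{theorem}[{\cite[Theorems~1.9 and~1.11]{IPTT}}]\label{thm:IPTT}
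Let $\Om_0\subset\R^3$ be a bounded connected domain with smooth boundary, not necessarily simply connected. Let $u_0,B_0\in C^\infty(\overline{\Om_0})$ be divergence-free, with $B_0\cdot n=0$ on $\pa\Om_0$. If the associated pressure satisfies \eqref{eq:Taylor}, then \eqref{eq:MHD} has a unique smooth solution on some interval $[0,T_0]$ with $T_0>0$.
\end{theorem}

The first cited theorem gives a solution in every Sobolev class with $s>5/2$. The continuation criterion in the second shows that the lifespan does not depend on $s$.

\subsection{An auxiliary potential flow}

\begin{lemma}\label{lem:aux}
There are $c_0>0$ and a smooth field $U=U(y')$ with $\tr\pa U=0$, depending only on $D,\sigma,A$, with the following property. For an $(\eps,A)$-admissible datum, set
\[
G^\delta=\tr\Big(\big(\pa z_0^+(\cdot+te_3)+\delta\,\pa U\big)\big(\pa z_0^-(\cdot-te_3)+\delta\,\pa U\big)\Big).
\]
For each $T<\infty$ and all sufficiently small $\delta>0$,
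\[
\fa[G^\delta]\ge c_0(\eps w_++\delta)(\eps w_-+\delta)\qquad\text{on }[0,T]\times\Ga_*.
\]
\end{lemma}

\begin{proof}
Let $b=\sup_Dy_1$ and $D_\eta=\{y'\in D:y_1>b-\eta\}$. For a small $\eta$ and a large $\lambda$, to be chosen below, set
\[
U=\pa\phi,\qquad\phi=2^{-1/2}\lambda^{-2}e^{\lambda(y_1-b+\eta/2)}\cos(\lambda y_2).
\]
The matrix $\pa U$ is symmetric and trace-free. Its Frobenius norm is $E=e^{\lambda(y_1-b+\eta/2)}$. Thus $E\ge1$ on $D_{\eta/2}$, and $E\le e^{-\lambda\eta/2}$ outside $D_\eta$.

Put $J=|\pa z_0^+(\cdot+te_3)|+|\pa z_0^-(\cdot-te_3)|\le C\eps(w_++w_-)$. Then $G^\delta\ge G^0+\delta^2E^2-\delta EJ$. On $D_\eta$ we use $\delta EJ\le\frac12\delta^2E^2+\frac12J^2$, and outside $D_\eta$ we use the smallness of $E$. This gives
\[
G^\delta\ge G^0+\tfrac12\delta^2\mathbf 1_{D_{\eta/2}}-\tfrac12J^2\mathbf 1_{D_\eta}-e^{-\lambda\eta/2}\delta J.
\]
The operator $\fa$ preserves order. Hopf's lemma on the connected domain $D$ gives $\fa[\mathbf 1_{D_{\eta/2}}]\ge c_\eta>0$. We estimate the two negative terms by Lemma~\ref{lem:elliptic}(i), using $|D_\eta|\le C\eta$.

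For $|y_3|\ge2T$ and $t\le T$, both $w_\pm$ are comparable to $w(y_3)$, with constants depending only on $\sigma$. In this region, with $\beta=\eps w(y_3)$, condition (c) therefore gives
\[
\fa[G^\delta]\ge c\beta^2+\tfrac12c_\eta\delta^2-C\eta^{1/4}\beta^2-Ce^{-\lambda\eta/2}\delta\beta.
\]
The constants $c,C$ do not depend on $\eta,\lambda,T$. Choose $\eta$ small and then $\lambda$ large. The right side is then bounded below by a fixed multiple of $(\beta+\delta)^2$.

On the compact region $|y_3|\le2T$, $t\le T$, we have $\fa[G^\delta]\to\af$ uniformly as $\delta\to0$. The claim there follows from (c) if $c_0\le(2A)^{-1}$.
\end{proof}

\subsection{Closing the tube}

\begin{lemma}\label{lem:tori}
There is $A'$, depending only on $D,\sigma,N,A$, with the following property. Let $\eps$ be small and let $(X_0,v_0)$ be $(\eps,A)$-admissible. For all large $R$ there are smooth data $(X_0^R,v_0^R)$ and weights $(w_R,h_R)$, all $2\pi R$-periodic in $y_3$, such that:
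\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.6em]
\item The constraints \textup{(a)} hold, and $X_0^R$ is an $A'$-bi-Lipschitz embedding of $\overline D\times(\R/2\pi R\mathbb Z)$ into $\R^3$.
\item For each $T$ and all $R\ge R_0(T)$, conditions \eqref{eq:weights}--\eqref{eq:I3} hold with $A'$ in place of $A$.
\item As $R\to\infty$, $(X_0^R,v_0^R,w_R)\to(X_0,v_0,w)$ in $C^\infty_{\rm loc}$, and $h_R\to h$ locally uniformly. For each $\alpha$, the functions $v_0^R$, $\pa^\alpha F_0^R$, and $\pa^\alpha M_0^{\pm,R}/w_R$ are bounded uniformly in $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\delta=R^{-1/2}$. We write $\cO(R^{-1})$ for a function each of whose derivatives is bounded by a constant times $R^{-1}$. That constant may depend on the datum and on the order of the derivative, but not on $R$. Since $\sigma>1$, both $v_0$ and $\pa_3\zeta$ are $\cO(R^{-1})$ on $|y_3|\ge R/8$.

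\step1{A cutoff that respects the constraints}
Fix an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $\chi_R=\chi(y_3/R)$. Let $\mathsf E$ be a linear extension operator from $\overline D$ to $\R^2$ that is bounded in every $C^k$ and produces functions with a fixed compact support. We apply it in $y'$, with $y_3$ as a parameter. For a scalar function $f$ on $\R^3$, define
\[
\mathcal If(x)=e_1\int_0^{x_1}f(r,x_2,x_3)\,dr.
\]
Then $\tr\pa(\mathcal If)=f$ and $\det\pa(\id+\mathcal If)=1+f$. Set
\[
\widetilde Y=\id+\chi_R\mathsf E\zeta,\qquad f_1=\mathsf E\Big(\frac1{\det\pa\widetilde Y}-1\Big),\qquad Y=\big(\id+\mathcal I(f_1\circ\widetilde Y^{-1})\big)\circ\widetilde Y.
\]
Both $\widetilde Y$ and $Y$ are diffeomorphisms of $\R^3$, and $\|Y-\id\|_{C^{N+1}}\le C\eps$. All higher derivatives are bounded uniformly in $R$. By construction, $\det\pa Y=1$ on $\Om_*$.

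The function $f_1$ is supported in $R\le|y_3|\le2R$. Hence $Y=X_0$ on $\Om_*\cap\{|y_3|\le R/2\}$, and $Y=\id$ for $|y_3|\ge3R$. On $|y_3|\ge R/8$ we have $\pa_3\widetilde Y=e_3+\cO(R^{-1})$. It follows that $\pa_3f_1$ and $\pa_3(f_1\circ\widetilde Y^{-1})$ are $\cO(R^{-1})$. Since $\mathcal I$ commutes with $\pa_3$, we get $\pa_3Y=e_3+\cO(R^{-1})$ for $|y_3|\ge R/4$.

For the velocity, set
\[
f_2=\mathsf E\tr\big((\pa Y)^{-1}\pa(\chi_Rv_0)\big),\qquad v=\chi_Rv_0-\mathcal I(f_2\circ Y^{-1})\circ Y.
\]
The function $f_2$ is $\cO(R^{-1})$ and is supported in $R/2\le|y_3|\le2R$. We have $\tr((\pa Y)^{-1}\pa v)=0$ on $\Om_*$. Moreover, $v=v_0$ for $|y_3|\le R/4$, $v=\cO(R^{-1})$ for $|y_3|\ge R/4$, and $v=0$ for $|y_3|\ge3R$. Since $3<\pi$, we can extend $Y-\id$ and $v$ smoothly from $|y_3|\le\pi R$ with period $2\pi R$.

\step2{Bending}
For bounded $x'$, define
\[
\mathcal B(x)=\big(\varrho\cos(x_3/R)-R,\ x_2,\ \varrho\sin(x_3/R)\big),\qquad\varrho=(R^2+2Rx_1)^{1/2}.
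\]
The matrix $\pa\mathcal B$ is a rotation times $\operatorname{diag}(R/\varrho,1,\varrho/R)$. So $\mathcal B$ preserves volume, $\pa^2\mathcal B=\cO(R^{-1})$, and $\mathcal B\to\id$ locally. It is also uniformly bi-Lipschitz when $x_3$ is taken modulo $2\pi R$. With $U$ from Lemma~\ref{lem:aux}, put
\[
X_0^R=\mathcal B\circ Y,\qquad F_0^R=\pa X_0^R,\qquad v_0^R=(\pa\mathcal B\circ Y)\,v+\delta F_0^RU.
\]
Volume preserving maps carry divergence-free fields to divergence-free fields. This gives (i), and \eqref{eq:I1} is immediate. Differentiating $v_0^R\pm\pa_3X_0^R$ and using Step~1, we obtain on $|y_3|\le\pi R$
\begin{equation}\label{eq:MR}
M_0^{\pm,R}=M_0^\pm+\delta\,\mathsf m+\cO(R^{-1}),\qquad\mathsf m=\pa U+(F_0^R)^{-1}(U\cdot\pa)F_0^R.
\end{equation}
For large $R$ we have $\|\mathsf m-\pa U\|_{C^{N-1}}\le C\eps$. We also have $|\pa^\alpha\pa_3\mathsf m|\le C\eps w+\cO(R^{-1})$ for $|\alpha|\le1$.

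\step3{The weights}
Let $d(s)=\operatorname{dist}(s,2\pi R\mathbb Z)$, and set
\[
w_R=(\chi_Rw)\circ d+\delta/\eps,\qquad h_R=h\circ d+\eta_R.
\]
The numbers $\eta_R\ge\delta/\eps$ will be chosen to tend to zero. The function $w_R$ is smooth, and $\eps w_R=\eps w\circ d+\delta+O(\delta^2)$. It satisfies $|(\log w_R)^{(j)}|\le C\langle d\rangle^{-j}$ for $1\le j\le4$. Since $d$ is $1$-Lipschitz, \eqref{eq:weights} holds as soon as $2T+2\le\min\{R,\eta_R^{-1}\}$. Formula \eqref{eq:MR} and $R^{-1}=\delta^2$ give the first part of \eqref{eq:I2} and the bounds in (iii).

For the second part of \eqref{eq:I2}, let $\gamma=\eps w/(\eps w+\delta)$. On $|y_3|\le\pi R$,
\[
\frac{M_0^{\pm,R}}{\eps w_R}=\gamma\,\frac{M_0^\pm}{\eps w}+(1-\gamma)\,\mathsf m+O(\delta)\qquad\text{in }C^2.
\]
We have $\gamma'=\gamma(1-\gamma)(\log w)'$. The functions $(\log w)'$ and $(\log w)''$ vanish at infinity, and $\gamma\to1$ locally uniformly as $R\to\infty$. Hence $\gamma'$ and $\gamma''$ tend to zero uniformly. For $|\alpha|\le1$ it follows that
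\[
\big|\pa^\alpha\pa_3(M_0^{\pm,R}/w_R)\big|\le C\eps\big(h+o(1)\big),
\]
where $o(1)$ is uniform in $y$. We choose $\eta_R\to0$ so as to dominate this term.

\step4{The Taylor sign}
Fix $T$, and let $\widetilde G^R$ be the source in \eqref{eq:I3} for the new data. Recall that $M_0^\pm=\pa z_0^\pm+O(\eps^2w)$. For $t\le T$, $|y_3|\le\frac32\pi R$, and large $R$, formula \eqref{eq:MR} and periodicity give
\[
|\widetilde G^R-G^\delta|\le C\eps(\eps w_++\delta)(\eps w_-+\delta).
\]
Elsewhere both sources are bounded. By Lemma~\ref{lem:elliptic}(i) and Lemma~\ref{lem:aux}, on $|y_3|\le\pi R$ we have
\[
\fa[\widetilde G^R]\ge(c_0-C\eps)(\eps w_++\delta)(\eps w_-+\delta)-Ce^{-cR}.
\]
The last term is negligible compared with $\delta^2=R^{-1}$. For small $\eps$ this proves \eqref{eq:I3} on one period, and hence everywhere.
\end{proof}

\begin{proposition}\label{prop:tori}
Let $\eps$ be small, depending only on $D,\sigma,N,A$. For each $T$ and all large $R$, the data $(X_0^R,v_0^R)$ generate a regular periodic solution of \eqref{eq:L} on $[0,T]$. It satisfies \eqref{eq:B} with the weights $(w_R,h_R)$. All derivatives of $X^R$ of positive order, and all derivatives of $p^R$, are bounded on $[0,T]\times\overline{\Om_*}$ uniformly in $R$.
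\end{proposition}

\begin{proof}
We use Sections~\ref{sec:low} and~\ref{sec:energy} with the constant $A'$. The image of $X_0^R$ is a smooth bounded connected domain. The corresponding Eulerian fields are divergence-free, and the magnetic field is tangent to the boundary. Steps~1 and~2 of Lemma~\ref{lem:low}, taken at $t=0$, give the Taylor sign. Theorem~\ref{thm:IPTT} provides a local smooth solution.

Let $X^R(t)$ be the flow of its velocity composed with $X_0^R$. The fields $\pa_3X^R$ and $B\circ X^R$ solve the same linear ordinary differential equation, with the same data, so they agree. Thus $X^R$ is a periodic regular solution of \eqref{eq:L}.

Let $T_*\le T$ be the supremum of the times up to which this solution exists and satisfies \eqref{eq:B}. By periodicity, the quantities in \eqref{eq:B} attain their maxima and vary continuously in time. So $T_*>0$. On $[0,T_*)$, Proposition~\ref{prop:energy}(iii) and Lemma~\ref{lem:elliptic} bound all spatial derivatives of $F^R$, $\pa z^{\pm,R}$, and $p^R$. The first equation in \eqref{eq:comm} bounds $z^{\pm,R}$ itself. Time derivatives are bounded by differentiating \eqref{eq:L} and \eqref{eq:p}. These bounds are uniform in $R$, by Lemma~\ref{lem:tori}(iii). In particular, the solution extends smoothly to $t=T_*$.

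By \eqref{eq:low-p}, the periodic map $X^R(t)-X_0^R$ has gradient at most $C\eps$. Since $D$ is smooth and connected, its Lipschitz constant is also at most $C\eps$. By Lemma~\ref{lem:tori}(i), $X^R(T_*)$ is still an embedding of $\overline D\times(\R/2\pi R\mathbb Z)$. By \eqref{eq:low-a}, the Taylor sign holds at $T_*$.

If $T_*<T$, Theorem~\ref{thm:IPTT} extends the solution past $T_*$. By \eqref{eq:improve}, the bounds \eqref{eq:B} persist for a short time. This contradicts the definition of $T_*$, so $T_*=T$.
\end{proof}

\section{Global existence, uniqueness, and scattering}\label{sec:proof}

We pass to the limit of infinite radius, prove uniqueness for the limit, and derive the asymptotics.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\step1{Existence and bounds}
By Proposition~\ref{prop:tori}, the Arzel\`a--Ascoli theorem, and a diagonal argument, a sequence $(X^R,p^R)$ with $R\to\infty$ converges in $C^\infty_{\rm loc}([0,\infty)\times\overline{\Om_*})$. The limit $(X,p)$ solves \eqref{eq:L} with the prescribed data. It is regular on each finite interval, and it satisfies \eqref{eq:B} with the weights \eqref{eq:wh}.

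Lemma~\ref{lem:low} and Proposition~\ref{prop:energy} therefore apply to the limit, for every $T$. Estimates \eqref{eq:low-a} and \eqref{eq:af-compare} give the first part of \eqref{eq:main-Taylor}, and condition (c) gives the second. Letting $T\to\infty$ in Proposition~\ref{prop:energy}(i) gives \eqref{eq:main-high}.

By \eqref{eq:low-p},
\begin{equation}\label{eq:dz}
\|\pa_\mp z^\pm\|_{N-1,s}=\|\nabla p\|_{N-1,s}\le C\eps^2W.
\end{equation}
Integration along characteristics proves the second bound in \eqref{eq:main-low}. Consequently,
\begin{equation}\label{eq:dX}
\|\pa_tX\|_{N-1,s}+\|\pa_3X-e_3\|_{N-1,s}\le C\eps(w_++w_-).
\end{equation}
Integrating in time and using Proposition~\ref{prop:energy}(ii), we obtain the first bound in \eqref{eq:main-low}. In particular $|F-I|\le C\eps$, so $X(t,\cdot)$ is a bi-Lipschitz embedding.

Fix $T$. On $[0,T]$, the functions $z^\pm$ and $p$ are $O(w(y_3))$, and all their derivatives are bounded. By interpolation on cells, each derivative is $O(w^{1/2})$. Since $w^{1/2}\in L^2(\R)$, the solution belongs to the class \eqref{eq:class}.

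\step2{Uniqueness}
Let $(\widetilde X,\widetilde p)$ be another solution in the class \eqref{eq:class} with the same data. No sign condition is assumed for it. Constants in this step may depend on both solutions and on $T$. Set
\[
\xi=\widetilde X-X,\qquad\pi=\widetilde p-p,\qquad V^\pm=\pa_\pm\xi-\xi\cdot\nabla z^\pm,\qquad P=\pi-\xi\cdot\nabla p,\qquad\varphi=\xi\cdot\nu.
\]
Let $\mathcal N_k=\|\xi\|_{H^k}+\|\pa_+\xi\|_{H^k}+\|\pa_-\xi\|_{H^k}$. Subtracting the two pressure equations and testing with $\pi$ gives $\|\pi\|_{H^1}\le C\mathcal N_1$.

The two Eulerian gradients are related by $\nabla_i\phi=\widetilde\nabla_i\phi+(\nabla_i\xi_j)\widetilde\nabla_j\phi$. Use this identity to subtract the two momentum equations and the two divergence constraints. By \eqref{eq:comm}, the linear terms combine as in Lemma~\ref{lem:good}:
\[
\pa_\mp V^\pm+V^\mp\cdot\nabla z^\pm+\nabla P=\mathcal Q_0,\qquad\diver V^\pm=\mathcal Q_\pm.
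\]
On $\Ga_*$ we have $P=a\varphi$ and $V^\pm\cdot\nu=\pa_\pm\varphi$. The remainders are bounded pointwise by
\[
C|\pa\xi|\big(|\pa\xi|+|\pa\pi|+|\pa\pa_+\xi|+|\pa\pa_-\xi|\big).
\]
Their $L^2$ norms are therefore at most $C\mathcal N_3^2$. Also $\|P\|_{L^2}+\|V^\pm\|_{L^2}\le C\mathcal N_3$. Define
\[
E=\int_{\Om_*}\big(|V^+|^2+|V^-|^2+|\xi|^2\big)\,dy+2\int_{\Ga_*}a\varphi^2\,dS.
\]
Since $a>0$, we have $E\ge c\mathcal N_0^2$. By \eqref{eq:low-da}, $|\pa_ta|\le Ca$. Integration by parts gives
\[
\frac{dE}{dt}\le CE+C\mathcal N_3^3.
\]
By interpolation, $\mathcal N_3^3\le C\mathcal N_0^2\mathcal N_9\le CE$. Since $E(0)=0$, Gr\"onwall's inequality gives $\xi=0$, and then $\pi=0$.

\step3{Continuous dependence}
For a sequence of data as in (iv), Proposition~\ref{prop:energy}(iii) gives bounds on all derivatives of the solutions that are uniform on finite time intervals. Any subsequential limit solves \eqref{eq:L} with the limiting data and satisfies \eqref{eq:main-low} and \eqref{eq:low-p}. As in Step~1, it belongs to the class \eqref{eq:class}. By Step~2 it equals $(X,p)$. Hence the whole sequence converges.
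\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:scattering}]
By \eqref{eq:dz},
\[
\Big\|\frac d{dt}z^+(t,\cdot-te_3)\Big\|_{N-1,s}\le C\eps^2w(s)\,w(s-2t).
\]
The right side is integrable in time, so the limit $z_\infty^+$ exists. The error at time $t$ is at most
\[
C\eps^2w(s)\int_t^\infty w(s-2t')\,dt'\le C\eps^2w(s).
\]
If $s\le t$, the integral is at most $C\langle t\rangle^{1-\sigma}$. If $s\ge t$, then $w(s)\le\langle t\rangle^{-\sigma}$. This proves the estimate for $z^+$, and the argument for $z^-$ is symmetric.

By \eqref{eq:dX}, $X(t)$ converges on each cell to a map $X_\infty$, at the stated rate when $|s|\le t/2$. The same estimate shows that $\pa_tX\to0$ and $\pa_3X\to e_3$ on each cell. Hence $X_\infty=\id+\zeta_\infty(y')$. Its image is $D_\infty\times\R$, where $D_\infty$ is the image of $D$ under the first two components of $X_\infty$. That planar map is close to the identity in $C^1$, and its Jacobian equals $\det\pa X_\infty=1$. Therefore $|D_\infty|=|D|$.
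\end{proof}

\end{document}
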